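\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\VV}{\mathbb V}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\OO}{\mathcal O}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\MW}{MW}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\hgt}{ht}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title[Mordell-Weil ranks for arbitrary holonomy]
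{A sublinear bound for Mordell-Weil ranks of isotrivial abelian
varieties with arbitrary holonomy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\A$ be an isotrivial abelian variety over $\CC(x,y)$, or any
elliptic curve over this field. We prove that its Mordell-Weil rank is
$O(n^{2/3}+c)$, where $n$ is the degree of the discriminant, $c$ is the
number of its components, and the constant depends only on $\dim\A$.
The holonomy group and the singularities of the discriminant are
arbitrary. If $\A$ is simple and its rank exceeds a fixed multiple of
$n^{2/3}$, then all its sections come from a function field in one
variable, after an extension of degree at most $\dim\A$.
\end{abstract}

\maketitle

\section{Introduction}

Put $K=\CC(x,y)$ and consider an abelian variety $\A$ over $K$. Its
Mordell-Weil group $\MW(\A)$, the quotient of $\A(K)$ by the points of
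the Chow trace, is finitely generated \cite{LN}. By the
\emph{discriminant} of $\A$ we mean the reduced union
$\Delta\subset\PP^2$ of the curves along which $\A$ has bad reduction.
We write $n$ for its degree.

Libgober \cite{L1} studied $\MW(\A)$ for isotrivial $\A$ under three
assumptions:

\smallskip
\noindent (a) the holonomy group is cyclic, say of order $d$;

\noindent (b) all singular points of $\Delta$ are of CM type;

\noindent (c) $\Delta$ is irreducible.
\smallskip

\noindent For a simple fiber with complex multiplication by
$\QQ(\zeta_d)$, his main theorem bounds the rank by $\phi(d)$ times the
multiplicity of the cyclotomic polynomial $\Phi_d$ in the Alexander
polynomial of $\Delta$. He asked whether isotrivial abelian varieties
over $K$ with a given fiber have bounded ranks, or at least satisfy a
non-trivial bound in terms of $n$.

Restriction to a general line gives the trivial bound $2n\dim\A$, and
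the published general bounds known to us are also linear. For the
elliptic curves with $j=0$ attached to a curve of degree $n=6k$ with
nodes and cusps, Cogolludo and Libgober \cite{CL} obtained $10k-2$, and
Kloosterman \cite{Kl} lowered this asymptotically to about $5.34k$. The
recent bounds of \cite{GMPSW} for elliptic fibrations come from
restriction to a curve and are linear in the degree of the Hodge bundle
on it. Abelian covers of the plane were treated in \cite{L2} under
conditions on the characteristic varieties. For non-abelian
representations one has the divisibility theorem of \cite{CF}, which
adds up the contributions of all singular points.

We obtain a power saving with none of the assumptions (a), (b), (c). For
elliptic curves isotriviality is not needed either. Let us say that $\A$
\emph{comes from a curve} if there are an extension $F/K$ of degree at
most $\dim\A$, a subfield $K_0\subset F$ of transcendence degree one
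over $\CC$, an abelian variety $\B\ne0$ over $K_0$, and a surjective
homomorphism $\A_F\to\B_F$ which maps $\A(K)$ into $\B(K_0)$ with finite
kernel.

\begin{theorem}\label{main}
For each $g$ there is a constant $C(g)$ with the following property. Let
$\A$ be an abelian variety of dimension $g$ over $\CC(x,y)$ which is
isotrivial or is an elliptic curve. Let its discriminant have degree $n$
and $c$ irreducible components. Then:

1. $\rk\MW(\A)\le C(g)\,(n^{2/3}+c)$.

2. If $\A$ is simple over $\CC(x,y)$ and $\rk\MW(\A)>C(g)\,n^{2/3}$,
then $\A$ comes from a curve.
\end{theorem}

This answers the second form of Libgober's question. The isotrivial case
is deduced from the following result on branched covers.

\begin{theorem}\label{covers}
For each finite group $G$ there is a constant $C(G)$ with the following
property. Let $X$ be a smooth projective model of a Galois cover of
$\PP^2$ with group $G$, whose branch curve has degree $n$ and $c$
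components. Let $L$ be an irreducible representation of $G$ and put
$W=(H^0(X,\Omega^1)\otimes L)^G$. Then:

1. $\dim W\le C(G)\,(n^{2/3}+c)$.

2. If $\dim W>C(G)\,n^{2/3}$, then $L=\Ind_{G_1}^GL_1$ for a subgroup
$G_1$ and a representation $L_1$ with the following property. If
$G_0\subset G_1$ is the kernel of $L_1$, then a model of $X/G_0$ has an
equivariant fibration with connected fibers over a curve $B$ on which
$G_1/G_0$ acts faithfully, and
\[
W\cong(H^0(X,\Omega^1)\otimes L_1)^{G_1}
 =(H^0(B,\Omega^1)\otimes L_1)^{G_1}.
\]
\end{theorem}

Passing to the Galois closure and summing over $L$ gives:

\begin{corollary}\label{irreg}
A smooth model of a $d$-sheeted cover of $\PP^2$, branched along a curve
of degree $n$ with $c$ components, has irregularity at most
$C(d)(n^{2/3}+c)$.
\end{corollary}

In particular the multiplicity of $\Phi_d$ occurring in Libgober's bound
is $O_d(n^{2/3})$. For cyclic covers the relation between irregularity
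and pencils goes back to de Franchis and Comessatti (cf.\ \cite{CC}),
and criteria for the existence of pencils are given in \cite{Ar} and
\cite{ACL}. For non-abelian groups one has to allow induction from a
subgroup. Neither this induction nor the term $c$ can be omitted from
Theorem \ref{covers} (cf.\ Example \ref{sym}).

The best statement one could hope for would have a constant in place of
$n^{2/3}$. We have not proved this, and we do not claim that the
exponent $2/3$ is optimal. Such a statement would reduce the first form
of Libgober's question to the case of one variable. In that case
boundedness of ranks is open even for elliptic curves over $\CC(t)$
(cf.\ \cite{SS}).

The paper is organized as follows. Section \ref{prelim} contains
preliminaries. In Section \ref{jets} we study the derivatives of the
logarithms of sections. A count of Wronskians, as in the classical
Pl\"ucker formulas, shows that $s$ independent sections give rise to
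foliations of degree $O(n/s)$. The main step, Lemma \ref{key}, bounds
the whole discriminant numerically by its part which is invariant under
one of these foliations. This produces a linear system of
self-intersection $O(n^2/s)$. In the absence of a pencil the same
self-intersection is at least of order $s^2$, which explains the
exponent. Sections \ref{galois} and \ref{elliptic} apply this to Galois
covers and to elliptic curves. Section \ref{proofmain} completes the
proof of Theorem \ref{main} and gives examples. The Appendix recalls a
local normal form for periods.

\section{Abelian varieties and finite extensions of $\CC(x,y)$}
\label{prelim}

\subsection{Isotrivial abelian varieties}\label{iso}

An isotrivial $\A$ over $K$ is the twist of a complex abelian variety
$A$ by a Galois extension $\CC(X)/K$. The Galois group
$G\subset\operatorname{Aut}A$ is the holonomy group, and $\Delta$ is the
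branch curve of the extension. We take for $X$ a smooth projective
$G$-surface. Then $\A(K)$ is the group of equivariant morphisms
$X\to A$, and
\begin{equation}\label{mwhom}
\MW(\A)\otimes\QQ=\Hom_G(\Alb X,A)\otimes\QQ
\end{equation}
(cf.\ \cite{L1}). Since $G$ embeds in $GL_{2g}(\mathbb Z)$, its order is
bounded in terms of $g=\dim A$.

\subsection{Models, degrees and heights}

Let $F/K$ be a finite extension. A \emph{model} of $F$ is a smooth
projective surface $Y$ with function field $F$ for which
$\varphi:Y\to\PP^2$ is a morphism. We put
\[
H=\varphi^*(\text{line}),\qquad R=K_Y-\varphi^*K_{\PP^2}\ge0,
\qquad e(F)=R\cdot H .
\]
The number $e(F)$ does not depend on $Y$, and does not decrease when $F$
is enlarged. If $\Sigma\subset\PP^2$ is the branch curve of $F$, then
$\deg\Sigma\le e(F)\le[F:K]\deg\Sigma$. The preimage $\Gamma$ of a
general line is smooth and connected, and $2g(\Gamma)-2\le e(F)$. The
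derivations $\partial_x,\partial_y$ are sections of $T_Y(R)$.

Given a real nef class $\gamma$ on $Y$, the degree of a sheaf is
$c_1\cdot\gamma$. Let $W$ be a finite dimensional complex vector space.
We identify an $F$-subspace $T\subset W^*\otimes F$ with the saturated
subsheaf of $W^*\otimes\OO_Y$ which it defines. Thus a quotient of two
such subspaces is a torsion free sheaf and has a degree. The line bundle
$\det T^*$ is generated by the Pl\"ucker coordinates outside a finite
set. Hence it is nef, and
\begin{equation}\label{neg}
\deg T\le0 .
\end{equation}

Let $q\in\Sym^\nu\Der F$ be a non-zero form with coefficients $a_i$ in
the basis $\partial_x,\partial_y$. Put
\[
Z(q)=-\sum_D\min_i(\operatorname{ord}_Da_i)\,D,\qquad
\hgt_\gamma(q)=Z(q)\cdot\gamma\ge0 .
\]
Then $q$ is a section of $(\Sym^\nu T_Y)(\nu R+Z(q))$. By Gauss' lemma
the height of a product is the sum of the heights. If the $a_i$ are
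proportional to sections of a line bundle, then $\hgt_\gamma(q)$ is at
most the degree of this bundle. Heights and degrees of subspaces with
respect to $H$ do not depend on the model, and are multiplied by
$[F':F]$ on passing to an extension $F'$.

Let $V=\partial_x-\lambda\partial_y$ with $\lambda\in F$, and put
$h=\hgt_H(V)$. After clearing denominators, the characteristic
polynomial of $\lambda$ over $K$ has as coefficients forms of degree $h$
on $\PP^2$. If $a$ is the leading one, then $a$ and $a\lambda$ are
sections of $\OO_Y(hH)$. Taking the discriminant of the minimal
polynomial, we also see that
\begin{equation}\label{branch}
\text{the branch curve of $K(\lambda)$ has degree at most }2[F:K]\,h .
\end{equation}

Finally, if $M$ is nef, then
\begin{equation}\label{hodge}
M^2\,(H\cdot\gamma)\le2\,(M\cdot H)(M\cdot\gamma).
\end{equation}
For $M^2>0$ this follows from the Hodge index theorem, by applying the
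Cauchy-Schwarz inequality to the projections of $H$ and $\gamma$ on
$M^\perp$. The index theorem also gives $H\cdot\gamma>0$ for
$\gamma\neq0$.

\subsection{Foliations and pencils}

A non-zero derivation $V$ of $F$ defines a foliation $\F$ on each model.
Its cotangent and conormal line bundles satisfy $K_Y=K_\F+N^*_\F$, and
$K_\F\cdot H\le e(F)+\hgt_H(V)$. The next lemma uses the
Bogomolov-Sommese theorem much as it is used for the Poincar\'e problem
in \cite{BM}.

\begin{lemma}\label{gamma}
Let $V=\partial_x-\lambda\partial_y$ with $\lambda\in F$. There is a
model $Y$ of $F$ such that, for each reduced $\F$-invariant divisor $D$
on $Y$, some nef class $\gamma\neq0$ satisfies
\[
(R+D)\cdot\gamma\le(e(F)+\hgt_H(V)+3)\,H\cdot\gamma .
\]
\end{lemma}

\begin{proof}
Start from the minimal resolution of the normalization of $\PP^2$ in
$F$. There $R-\varphi^*\Sigma$ has non-negative degree on the
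exceptional curves and non-positive coefficients along all other curves.
By the negativity lemma $R\le\varphi^*\Sigma$. With $a,h$ as above, $aV$
is a section of $T_Y(R+hH)$. Therefore $(e(F)+h)H-K_\F$ is effective.

This property is preserved by blowing up singular points of $\F$. By
Seidenberg's theorem (cf.\ \cite[Ch.~1]{Br}), finitely many such
blow-ups make all singularities reduced. Blow up each singular point
once more. On the resulting model every reduced invariant divisor $D$
has simple normal crossings, and $N^*_\F(D)\subset\Omega^1_Y(\log D)$.
By the Bogomolov-Sommese theorem \cite[Cor.~6.9]{EV}, an invertible
subsheaf of $\Omega^1_Y(\log D)$ is not big. Hence
$(N^*_\F+D)\cdot\gamma\le0$ for some nef $\gamma\ne0$. It remains to
write $R+D=K_\F+(N^*_\F+D)+3H$.
\end{proof}

\begin{lemma}\label{count}
Let $Y$ be a model of $F$ mapping onto a smooth projective curve $B_0$,
and let $\Delta\subset\PP^2$ be a curve with $c$ components. Let $\VV$
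be a local system on $B_0-S$ with non-trivial monodromy at each point of
the finite set $S$. Suppose that its pull-back has trivial monodromy
around each curve of $Y$ which is not mapped into $\Delta$. Then
\[
4g(B_0)+|S|\le2e(F)+4+[F:K]\,c .
\]
\end{lemma}

\begin{proof}
At most $[F:K]c$ fibers contain a curve dominating a component of
$\Delta$. Let $S'$ consist of the remaining points of $S$. In a fiber
over $S'$, each component not contracted by $\varphi$ has multiplicity
at least $2$. So the map $\Gamma\to B_0$, of degree $\nu\ge1$, ramifies
at every point over $S'$. The Riemann-Hurwitz formula gives
$e(F)\ge\nu\,(2g(B_0)-2+|S'|/2)$.
\end{proof}

\section{Jet systems and their characteristic foliations}\label{jets}

The main result of this section is Proposition \ref{engine}. We write
$U\lesssim U'$ if $U\le CU'$ for a constant $C$ depending only on the
integer $b$ in the following definition.

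\subsection{Definition and statement}

\begin{dfn}\label{system}
Let $[F:K]\le b$. A \emph{jet system of type $b$} over $F$ consists of
the following data.

(i) A finite dimensional complex vector space $W$, and subspaces
$0=T_0\subset T_1\subset\cdots$ with union $W^*\otimes F$, such that
$\partial T_k\subset T_{k+1}$ for all $\partial\in\Der F$. We put
$\G_k=T_k/T_{k-1}$. Derivations induce commuting $F$-linear maps
$\theta_\partial:\G_k\to\G_{k+1}$.

(ii) An $F$-vector space $E$, and for $k\ge2$ surjections
$\sigma:\Sym^k\Der F\otimes E\to\G_k$ which turn multiplication by
$\partial$ into $\theta_\partial$.

(iii) On each model $Y$, a vector bundle $E_Y$ with generic fiber $E$
and a reduced divisor $\Delta_Y$, such that $n_F=\Delta_Y\cdot H$ is
independent of $Y$.

For a nef class $\gamma$ on $Y$ we put
\[
N=\Delta_Y\cdot\gamma,\qquad\eta=R\cdot\gamma .
\]
We require that $\dim E\le b$ and $\dim T_1\le b$, and that the
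following hold for all $Y$ and $\gamma$.

J1. One has $\deg T_1\ge-b(N+\eta)$. Each non-zero torsion free quotient
of $E_Y$ has slope at least $N/b-\eta$.

J2. At a general point of any prime divisor $D$ there are analytic
coordinates $t,z$, with $D=\{t=0\}$, having the following property. For
a local section $\epsilon$ of $E_Y$ and $i+j\geq2$, the section
$\sigma(\partial_t^i\partial_z^j\otimes\epsilon)$ of $\G_{i+j}$ has at
most a double pole along $D$. It is regular if $j\ge2$ or
$D\not\subset\Delta_Y$.
\end{dfn}

A subspace $W_1\subset W$ inherits a jet system of type $b$, formed by
the images of the $T_k$. Indeed, by (\ref{neg}) the degree of the image
of $T_1$ is at least $\deg T_1$.

We say that a jet system \emph{survives} over a finite extension $F'/F$
if, after extension of scalars, J1 and J2 hold on the models of $F'$
with the same $b$, for suitable $E_Y$ and $\Delta_Y$.

\begin{prop}\label{engine}
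There is a constant $C_0(b)$ with the following property. Consider a jet
system of type $b$ over $F$, and put $s=\dim W$, $e=e(F)$ and
$\delta=e+1+n_F/s$. Assume that $s\ge C_0$ and $n_F\ge C_0(e+1)$.

1. If $V\neq0$ is a derivation with $\theta_V=0$, then
$\hgt_H(V)\lesssim\delta$.

2. There is a Galois extension $F'/F$ with $[F':F]\lesssim1$ and
$e(F')\lesssim\delta$ for which the following holds. Suppose that the
system survives over $F'$, and let $p$ be a general point of a model of
$F$. Then there are a curve $\Gamma_p$ through $p$ and a subspace
$W_p\subset W$ of codimension $\lesssim\sqrt{n_F\delta}$ such that $T_2$
annihilates $W_p$ at the points of $\Gamma_p$.
\end{prop}

\subsection{Dimensions and degrees of the graded pieces}

Put $\rho_k=\dim\G_k$ and $d_k=\deg\G_k$. We write $\theta_x,\theta_y$
for the maps induced by $\partial_x,\partial_y$.

\begin{lemma}\label{lower}
For $k\ge2$ one has $d_k\ge\rho_k\,(N/b-(k+1)\eta)-4bN$.
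\end{lemma}

\begin{proof}
The monomials in $\partial_x,\partial_y$ map $E_Y(-kR)^{k+1}$ to
$\Sym^kT_Y\otimes E_Y$. Let $\mathcal I$ be the image of this sheaf,
under $\sigma$, in the generic fiber of $\G_k$. It has rank $\rho_k$,
and by J1 its slope is at least $N/b-(k+1)\eta$. By J2 the sheaf
$(\mathcal I+\G_k)/\G_k$ has length at most $4b$ along each component of
$\Delta_Y$, and length zero along all other curves.
\end{proof}

\begin{lemma}\label{thin}
Put $w_0=16b^2$ and assume $n_F>2b(2w_0+1)e(F)$. After a linear change
of the coordinates $x,y$, for all $k\ge2w_0$ one has $\rho_k\le w_0$ and
$\theta_y:\G_k\to\G_{k+1}$ is surjective. In particular
$\dim T_k\lesssim k$.
\end{lemma}

\begin{proof}
Take $\gamma=H$. By (\ref{neg}), J1 and Lemma \ref{lower},
\[
0\ge\deg T_{2w_0}\ge-2bn_F+\sum_{k=2}^{2w_0}
\Big(\frac{\rho_kn_F}{2b}-4bn_F\Big).
\]
Hence $\sum_{k=2}^{2w_0}\rho_k\le w_0^2$, and $\rho_k\le w_0<k$ for some
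$k\le2w_0$.

We now argue as in the theorems of Macaulay and Green (cf.\ \cite{Gr}).
Suppose that $\theta_v:\G_k\to\G_{k+1}$ is not surjective, and let
$\ell\ne0$ be a linear form on $\Der F$ vanishing on $v$. A non-zero
functional on the cokernel pulls back under $\sigma$ to
$\ell^{k+1}\otimes\epsilon^*$, with $0\ne\epsilon^*\in E^*$. Composing
with $\theta_{v'}$, where $\ell(v')\ne0$, shows that
$\ell^k\otimes\epsilon^*$ is a functional on $\G_k$. For $k+1$ pairwise
non-proportional $v$ such functionals are linearly independent. As
$\rho_k\le k$, the map $\theta_v$ is surjective for some constant
combination $v$ of $\partial_x,\partial_y$. We take it for $\partial_y$.

Finally, for $l\ge2$ the space $\G_{l+1}$ is spanned by the images of
$\G_l$. So for any derivation $v$ and $k\ge2$,
\begin{equation}\label{upward}
\theta_v\G_k=\G_{k+1}\quad\text{implies}\quad
\theta_v\G_l=\G_{l+1}\ \text{ for all }l\ge k.\qedhere
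\end{equation}
\end{proof}

In the next two lemmas we assume J1, J2 and the conclusion of Lemma
\ref{thin}. The bound on $[F:K]$ is not used in them.

Call an interval $[a,a']$ \emph{stable} if $2w_0\le a<a'$ and $\rho_k$
has a constant value $w>0$ on it. On such an interval the maps
$\theta_y$ identify the spaces $\G_k$ with each other, compatibly with
the endomorphism $\theta_y^{-1}\theta_x$. The \emph{characteristic form}
of the interval is
\[
\chi=\det(\partial_x-\partial_y\cdot\theta_y^{-1}\theta_x)
\in\Sym^w\Der F .
\]
By the Cayley-Hamilton theorem, $\chi(\theta)$ vanishes on $\G_k$ for
$a\le k\le a'-w$.

\begin{lemma}\label{height}
One has $|\deg T_k|\lesssim k(N+k\eta)$ for all $k$. On a stable
interval with $a'\ge4a$ one has
\[
|d_k|\lesssim N+k\eta\quad(a\le k\le a'/2),\qquad
\hgt_\gamma(\chi)\lesssim N/a'+\eta .
\]
\end{lemma}

\begin{proof}
Since $\rho_k\lesssim1$, Lemma \ref{lower} and J1 give
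$-d_k\lesssim N+k\eta$ for all $k$. Together with (\ref{neg}) this
proves the first claim. For $a\le k<a'$ the coefficients of the
polynomial $\det(\xi_1\theta_y-\xi_2\theta_x)$ are morphisms
$\det\G_k\to(\det\G_{k+1})(wR)$, and they are proportional to the
coefficients of $\chi$. Thus
\begin{equation}\label{convex}
0\le\hgt_\gamma(\chi)\le d_{k+1}-d_k+w\eta .
\end{equation}
If $2k\le a'$, it follows that
$0\ge\deg T_{2k}\ge\deg T_k+kd_k-wk^2\eta$. This bounds $d_k$ from
above. For the last claim, sum (\ref{convex}) from
$\lfloor a'/4\rfloor$ to $2\lfloor a'/4\rfloor-1$.
\end{proof}

\subsection{The invariant part of the discriminant}

\begin{lemma}\label{key}
There is a constant $k_1(b)$ with the following property. Let
$V=\partial_x-\lambda\partial_y$ with $\lambda\in F$, and suppose that
$\theta_V\G_k\ne\G_{k+1}$ for some $k\ge k_1$. On a model $Y$, let
$\Delta_V$ be the sum of the components of $\Delta_Y$ which are
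invariant under the foliation defined by $V$. Then, for every nef
$\gamma$,
\[
\Delta_Y\cdot\gamma\lesssim(\Delta_V+R)\cdot\gamma .
\]
\end{lemma}

\begin{proof}
Let $m$ be a large integer, to be chosen at the end in terms of $b$.
Until then the implied constants do not depend on $m$. By
(\ref{upward}), $\theta_V\G_k\neq\G_{k+1}$ for all $2\le k\le k_1$. In
particular $\rho_k$ is positive, non-increasing and at most $w_0$ on
$[2w_0,k_1]$. So if $k_1$ is large in terms of $b$ and $m$, there is a
stable interval $[a,a']$ with
\[
8m^2\big(1+m(w_0+1)\big)^m a\le a'\le k_1 .
\]
Its characteristic form is $\chi=V^\mu q$, where $\mu\ge1$ and $q$ is
prime to $V$. Let $P_k\subset\G_k$ be the generalized
$\lambda$-eigenspace of $\theta_y^{-1}\theta_x$, and let
$p_k=\deg P_k$. We estimate $p_k$ from both sides.

{\it Step 1. Modified filtrations.}
We raise the filtration repeatedly in the direction of $P$. The
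operation resembles the modifications of \cite{Si}, with an eigenspace
in place of the destabilizing subsheaf. Put $T^0_l=T_l$. Suppose that
subspaces $T_l^j$ have been defined for $a-1\le l\le a'-j$, that
$\partial T^j_l\subset T^j_{l+1}$, and that on the quotients
$\G^j_l=T^j_l/T^j_{l-1}$ the maps $\theta_y$ are bijective and have
characteristic form $\chi$. Let $P^j_l\subset\G^j_l$ be the generalized
$\lambda$-eigenspace, and let $T^{j+1}_l$ be the preimage of $P^j_{l+1}$
in $T^j_{l+1}$. Since $\theta_\partial P^j_l\subset P^j_{l+1}$, we have
$\partial T^{j+1}_l\subset T^{j+1}_{l+1}$. There are exact sequences of
torsion free sheaves
\begin{equation}\label{modif}
0\to\G^j_l/P^j_l\to\G^{j+1}_l\to P^j_{l+1}\to0 ,
\end{equation}
compatible with the maps $\theta$. Hence the new filtration has the same
properties, and the construction continues. All indices used below
satisfy $l+j\le a'/2$.

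Write $d^j_l=\deg\G^j_l$, $p^j_l=\deg P^j_l$ and
$\beta=w(w\eta+\hgt_\gamma(\chi))$. We have three inequalities.

(A) Each of $d^j_l$, $p^j_l$ and $d^j_l-p^j_l$ drops by at most $\beta$
when $l$ increases by one. Indeed, $\theta_y$ maps each of the three
sheaves injectively to the next one twisted by $R$.

(B) $p^{j+1}_{l+w}\ge p^j_{l+1}-\beta\ge p_l^j-2\beta$. Indeed, the map
$q(\theta)\theta_y^\mu:\G^{j+1}_l\to\G^{j+1}_{l+w}$ kills the left term
of (\ref{modif}), and its generic image is $P^{j+1}_{l+w}$. So it embeds
$P^j_{l+1}$ in $P^{j+1}_{l+w}(wR+Z(q))$, and
$\hgt_\gamma(q)\le\hgt_\gamma(\chi)$.

(C) $d^{j+1}_l=(d^j_l-p^j_l)+p^j_{l+1}\le d^j_{l+1}+\beta$, by
(\ref{modif}) and (A).

{\it Step 2. An upper bound for $p_k$.}
Let $k\ge a$, $j\ge1$ and $l=k+jw$. By (A) and (B),
\[
\deg T^j_l=\deg T_k+\sum_{i=k+1}^ld_i+\sum_{i=0}^{j-1}p^i_{l+1}
\ge\deg T_k+jw\,d_k+j\,p_k-O(j^2\beta).
\]
On the other hand, by (\ref{neg}), (C) and (A),
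\[
\deg T^j_l=\deg T^j_k+\sum_{i=k+1}^ld^j_i\le jw\,d_{l+j}+O(j^2\beta).
\]
Therefore
\begin{equation}\label{upper}
p_k\le\frac{|\deg T_k|}{j}+w\,(d_{l+j}-d_k)+O(j\beta).
\end{equation}
Put $Q=1+m(w+1)$. The numbers $2aQ^i$ with $0\le i\le m$ are at most
$a'/4m^2$. By Lemma \ref{height}, $|d_k|\lesssim N+a'\eta$ at each of
them. Hence for some $k=2aQ^i$ with $i<m$ we have
$d_{Qk}-d_k\lesssim(N+a'\eta)/m$. Fix this $k$ and take $j=mk$, so that
$l+j=Qk$. Lemma \ref{height} gives $\beta\lesssim N/a'+\eta$, and
(\ref{upper}) yields
\begin{equation}\label{pk}
p_k\lesssim N/m+a'\eta .
\end{equation}

{\it Step 3. A lower bound for $p_k$.}
Note that $k\ge2a>a+w$. Let $S$ run through the monomials of degree
$k-w+\mu$ in $\partial_x,\partial_y$. The elements
$\sigma(qS\otimes\epsilon)$ span $P_k$ over $F$. We claim that they
define a morphism
\[
\bigoplus_SE_Y(-kR-Z(q)-2\Delta_V)\longrightarrow P_k .
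\]
After the twist by $-kR-Z(q)$ we may regard $q$ and $S$ as regular
sections of symmetric powers of $T_Y$. By J2 it remains to consider a
non-invariant component $D$ of $\Delta_Y$. At its general point a
generator $v$ of the foliation and $\partial_z$ form a frame of $T_Y$.
Since $\deg S\ge\mu+1$, we can write $S=v^\mu S_1+\partial_z^2S_2$ with
regular $S_1,S_2$. The first summand contributes zero, because $qv^\mu$
is proportional to $\chi$ and $\chi(\theta)$ kills $\G_{k-w}$. The
second contributes a regular section by J2. This proves the claim.

By J1 we obtain
\[
p_k\ge\mu\,\big(N/b-(k+1)\eta-\hgt_\gamma(\chi)
 -2\Delta_V\cdot\gamma\big).
\]
Comparison with (\ref{pk}) and Lemma \ref{height} gives
$N\lesssim N/m+a'\eta+\Delta_V\cdot\gamma$. Now choose $m$ so large that
the first term on the right can be absorbed. Since $a'\le k_1$, the
lemma follows.
\end{proof}

\subsection{Proof of Proposition \ref{engine}}

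For large $C_0$ Lemma \ref{thin} applies. If $\rho_k=0$ for some
$k\ge2$, then $T_k=W^*\otimes F$, and so $s\lesssim k$. Since $\rho_k$
drops at most $w_0$ times beyond $2w_0$, there is a stable interval
$[a,4a]$ with $a\gtrsim s$. We may assume $a\ge k_1$. By Lemma
\ref{height} its characteristic form satisfies
$\hgt_H(\chi)\lesssim\delta$. If $\theta_V=0$, then $V$ divides $\chi$.
This proves 1.

Let $F'$ be the splitting field of $\chi$. Its degree is bounded, and
(\ref{branch}), applied to each linear factor of $\chi$, gives
$e(F')\lesssim\delta$. Suppose that the system survives over $F'$, and
let $V=\partial_x-\lambda\partial_y$ be a factor of $\chi$. Then
$\theta_V\G_a\ne\G_{a+1}$. Choose a model $Y$ of $F'$ and a class
$\gamma\neq0$ by Lemma \ref{gamma}, with $D=\Delta_V$. By Lemma
\ref{key},
\[
N+\eta\lesssim(\Delta_V+R)\cdot\gamma\lesssim\delta\,H\cdot\gamma .
\]
Consider the nef line bundle $M=\det T_2^*$ on $Y$. The first claim of
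Lemma \ref{height} gives $M\cdot\gamma\lesssim N+\eta$. Applied over
$F$, it also gives $M\cdot H\lesssim n_F+e\lesssim n_F$. By
(\ref{hodge}) we conclude that
\[
M^2\lesssim n_F\delta .
\]

Let $p\in Y$ be general, so that all $T_k$ are subbundles near $p$. Put
$k=\lfloor\sqrt{M^2}\rfloor+2$, and let $W_p$ be the annihilator of the
fiber of $T_k$ at $p$. Its codimension is
$\dim T_k\lesssim\sqrt{n_F\delta}$. Let $I\subset\OO_{Y,p}$ be the ideal
generated by the functions $\langle\xi,\nu\rangle$, where $\nu\in W_p$
and $\xi$ is a local section of $T_2$. The derivatives of $\xi$ of order
at most $k-2$ lie in $T_k$. Hence $I\subset\mathfrak m_p^{k-1}$.

The ideal $I$ is also generated by the global sections
$\nu\wedge\nu_2\wedge\dots\wedge\nu_r$ of $M$, where $r=\dim T_2$,
$\nu\in W_p$ and $\nu_i\in W$. Suppose that $p$ is an isolated zero of
$I$. Then two general members of the moving part $M'$ of this linear
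system meet at $p$ with multiplicity at least $(k-1)^2>M^2$. But
$M'^2\le M^2$, since both classes are nef and $M-M'$ is effective. This
contradiction shows that $I$ vanishes on a curve through $p$. Its image
in a model of $F$ is the required $\Gamma_p$. \qed

\begin{corollary}\label{vertical}
After increasing $C_0$, the following holds under the assumptions of
Proposition \ref{engine}. Let $V\ne0$ be a derivation, with foliation
$\F$. Suppose that for some $W_1\subset W$ of dimension at least $s/2$
the images of all $T_k$ in $W_1^*\otimes F$ are stable under $V$. Then
$\Hom(E_Y,K_\F)=0$.
\end{corollary}

\begin{proof}
Part 1 of the proposition, applied to $W_1$, gives
$K_\F\cdot H\lesssim\delta$. For large $C_0$ this is smaller than
$n_F/b-e$, and J1 applies.
\end{proof}

\section{One-forms on Galois covers of the plane}\label{galois}

\subsection{The jet system of a representation}

Let $\CC(X)/F$ be a Galois extension with group $G$, where $X$ is a
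smooth projective $G$-surface. Let $L$ be a faithful representation of
$G$ of dimension $r$, and let $W\subset(H^0(X,\Omega^1)\otimes L)^G$ be
a subspace. Locally an element of $W$ has the form $du$, where $u$ is a
holomorphic function with values in $L$.

Put $E=(\CC(X)\otimes L^*)^G$. Let $T_k\subset W^*\otimes F$ be spanned
by the functionals
\[
du\mapsto\epsilon(\partial_1\cdots\partial_iu),\qquad
1\le i\le k,\quad\epsilon\in E,\quad
\partial_1,\dots,\partial_i\in\Der F .
\]
The same formula with $i=k$ defines $\sigma$, here for all $k\ge1$. The
union of the $T_k$ is stable under derivations, hence is defined over
$\CC$. It annihilates no non-zero form, so it equals $W^*\otimes F$.

For a model $Y$ of $F$, let $\psi:\tilde Y\to Y$ be its normalization in
$\CC(X)$. Let $\Delta_Y$ be the branch divisor of $\psi$, and let $E_Y$
be the dual of $\mathcal L=(\psi_*\OO_{\tilde Y}\otimes L)^G$.

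\begin{lemma}\label{finitejet}
If $L$ is isotypic, then J1 and J2 hold for every $b\ge4r|G|$.
\end{lemma}

\begin{proof}
Near a general point of $D=\{t=0\}$, diagonalize the inertia group on
$L$. The sections of $\mathcal L$ are the vectors $(t^{\alpha_i}f_i)$
with $f_i$ holomorphic. Here $0\le\alpha_i<1$, and all $\alpha_i$ vanish
if $D\not\subset\Delta_Y$. Up to a constant, each $u$ is such a vector,
and we regard its components $f_i$ as functions with values in $W^*$.
Then $\partial_zf_i$ and $(t\partial_t+\alpha_i)f_i$ are regular
sections of $T_1$, and so is $\partial_tf_i$ when $\alpha_i=0$. Their
derivatives of order $k-1$ are regular sections of $T_k$. This proves J2
for all $k\ge1$, with at most simple poles.

Next let $\mathcal M\subset\mathcal L$ be a non-zero subsheaf. The
values of its sections span a non-zero subrepresentation of $L$, which
is faithful since $L$ is isotypic. For $h\in G-\{1\}$, let
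$R_h\subset\tilde Y$ be the reduced divisor fixed pointwise by $h$. The
sections of $\mathcal L$ are equivariant, so $h-1$ defines a non-zero
map
\[
\psi^*\mathcal M\longrightarrow L\otimes\OO_{\tilde Y}(-R_h).
\]
Compute degrees with respect to $\psi^*\gamma$. In codimension one the
kernel embeds in a trivial bundle, so its degree is at most $0$. The
image has degree at most $-R_h\cdot\psi^*\gamma$. Thus
$|G|\deg\mathcal M\le-R_h\cdot\psi^*\gamma$. Since
$\sum_hR_h\ge\frac12\psi^*\Delta_Y$, summation over $h$ gives
$\deg\mathcal M\le-N/(2|G|)$. For trivial $G$ this is clear, as $N=0$.

Dually, the quotients of $E_Y$ have slope at least $N/(2r|G|)$. The
proof of Lemma \ref{lower} now applies with $k=1$ and gives
$\deg T_1\ge-2r(N+\eta)$.
\end{proof}

\begin{lemma}\label{pencil}
Let $L$ be irreducible. Suppose that $T_2$ annihilates a subspace
$W_p\ne0$ along a curve through a very general point $p$. Then there is
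an equivariant fibration $X\to B$ with connected fibers such that $G$
acts faithfully on the curve $B$ and the forms in $W_p$ are pulled back
from $B$.
\end{lemma}

\begin{proof}
The forms in $W_p$ vanish along an irreducible curve
$\tilde\Gamma\subset X$ through a very general point. Let
$A'\subset\Alb X$ be the abelian subvariety generated by the differences
of points of $\tilde\Gamma$. The components of our forms are pulled back
by the map $X\to\Alb X/A'$, which contracts $\tilde\Gamma$. There are
only countably many abelian subvarieties of $\Alb X$, and a generically
finite map contracts finitely many curves. Hence the image of our map is
a curve. Let $X\to B$ be its Stein factorization. The components of a
non-zero element of $W_p$ span a $G$-stable space isomorphic to $L^*$
inside $H^0(B,\Omega^1)$. So $G$ preserves the fibration and acts
faithfully on $B$.
\end{proof}

\subsection{Proof of Theorem \ref{covers}}

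Here the implied constants depend only on $|G|$. Put $s=\dim W$. The
preimage of a general line in $X$ is a connected, nef and big curve, so
its Jacobian maps onto $\Alb X$. Hence $s\lesssim n$. We may assume that
$s>Cn^{2/3}$, where $C$ is large compared with all implied constants.
Thus $n\ge1$ and
\begin{equation}\label{large}
1\lesssim n/s\le C^{-3/2}s^{1/2}.
\end{equation}

{\it Step 1. Passing to a subgroup.}
Consider a presentation $L=\Ind_{G_1}^GL_1$ for which the field
$F=\CC(X)^{G_1}$ satisfies $e(F)\lesssim n/s$. We begin with $G_1=G$. By
Frobenius reciprocity $W\cong(H^0(X,\Omega^1)\otimes L_1)^{G_1}$. Let
$G_0$ be the kernel of $L_1$, put $\bar G=G_1/G_0$, and let $\bar X$ be
a smooth equivariant model of $X/G_0$. Lemma \ref{finitejet}, applied to
$\bar X$, gives a jet system over $F$ with space $W$ and
$n_F\lesssim n$.

The preimage of a line in $\bar X$ shows that $s\lesssim n_F+e(F)+1$. By
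(\ref{large}) we get $n_F\gtrsim s$, and the assumptions of Proposition
\ref{engine} hold, with $\delta\lesssim n/s$. Let $F'$ be the field
which it provides. The Galois group $G'$ of $\CC(\bar X)F'$ over $F'$ is
a normal subgroup of $\bar G$.

Suppose that $L_1$ is not isotypic as a representation of $G'$. By
Clifford's theorem it is then induced from a proper subgroup of $\bar G$
containing $G'$. The fixed field $F_1$ of this subgroup lies in $F'$, so
$e(F_1)\le e(F')\lesssim n/s$. We replace $G_1$ by the preimage of this
subgroup and start again. The dimension of $L_1$ drops each time, so
this happens fewer than $\dim L$ times and the constants remain bounded.

{\it Step 2. The pencil.}
We may now assume that $L_1$ is isotypic for $G'$. By Lemma
\ref{finitejet} the jet system survives over $F'$. For a very general
$p$, Proposition \ref{engine} gives a subspace $W_p$ of codimension
$\lesssim n/\sqrt s\le C^{-3/2}s$. So $\dim W_p\ge s/2$, and Lemma
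\ref{pencil} gives a fibration $\bar X\to B$. Put
$K_0=\CC(B)^{\bar G}\subset F$. As $\bar G$ acts faithfully on $B$, we
have $\CC(\bar X)=F\cdot\CC(B)$.

Let $V\ne0$ be a derivation of $F$ vanishing on $K_0$, with foliation
$\F$. The images of the $T_k$ in $W_p^*\otimes F$ are defined over
$K_0$, so they are stable under $V$. Since the cover is pulled back from
$B/\bar G$, all components of $\Delta_Y$ are $\F$-invariant. A local
generator $v$ of $\F$ therefore preserves the modules
$t^{\alpha_i}\OO_Y$. It follows that each $du\in W$ defines a morphism
$E_Y\to K_\F$, by $\epsilon\otimes v\mapsto\epsilon(vu)$. This morphism
is zero by Corollary \ref{vertical}. So all forms in $W$ vanish on the
general fiber of $\bar X\to B$, and are pulled back from $B$. This
proves 2.

{\it Step 3. The number of branch points.}
Apply Lemma \ref{count} to $B_0=B/\bar G$ and the local system defined
by $L_1$. With the Riemann-Hurwitz formula for $B\to B_0$ it gives
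\[
s\le g(B)\lesssim e(F)+1+c\lesssim n^{1/3}+c .
\]
This proves 1. \qed

\section{Elliptic curves with non-constant modulus}\label{elliptic}

\subsection{The jet system of Manin's operators}

Let $\A$ be an elliptic curve over $F$ with non-constant invariant $J$,
and let $W\subset\A(F)\otimes\CC$ be a subspace. Let $\VV$ be the local
system of rational homology of the fibers over a small Zariski open set
$U$. The monodromy of the elliptic logarithm defines a map
$\A(F)\otimes\QQ\to H^1(U,\VV)$. A section with a single-valued
logarithm is infinitely divisible in $\A(F)$. So by the Lang-N\'eron
theorem \cite{LN} this map is injective.

Let $E$ be the space of invariant differentials, and fix
$0\neq\varpi\in E$. Each $\nu\in W$ has a logarithm $u=\int\varpi$,
defined up to complex linear combinations of the periods of $\varpi$.
Following Manin \cite{Ma}, consider the differential operators $\Lambda$
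with coefficients in $F$ which kill the periods. For these $\Lambda u$
is single-valued, and it is rational by Lemma \ref{normal}. Let $T_k$
consist of the functionals $\nu\mapsto\Lambda u$ with $\Lambda$ of order
at most $k$.

Since $J$ is not constant, $\varpi$ and its first derivatives span the
de Rham cohomology of $\A$. So every operator agrees on the periods with
one of order at most $1$. Hence each $S\in\Sym^k\Der F$ with $k\ge2$ is
the symbol of some $\Lambda$ as above. We let $\sigma(S\otimes\varpi)$
be the class of $\Lambda u$ in $\G_k$.

The union of the $T_k$ is stable under derivations, hence is defined
over $\CC$. If it annihilates $\nu$, then $u$ solves the Picard-Fuchs
system and is a combination of periods. The class of $\nu$ in
$H^1(U,\VV_\CC)$ is then zero, and $\nu=0$. So this union is
$W^*\otimes F$.

On a model $Y$, let $E_Y$ be the line bundle generated along each prime
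divisor by the differential of a minimal Weierstrass equation. Let
$\Delta'$ be the reduced divisor of bad reduction. Let $\Delta''$ be the
sum of the curves of good reduction along which the differential of the
period ratio vanishes. Put $\Delta_Y=\Delta'+\Delta''$.

\begin{lemma}\label{elljet}
Conditions J1 and J2 hold with $b=36$. For $F=K$ one has
$n\le n_F\le3n$.
\end{lemma}

\begin{proof}
We use the normal form of Lemma \ref{normal}. The logarithms $u$ are
holomorphic, and the periods are spanned by $t^{-\alpha}$ and
$t^{-\alpha}\tau$. If $\tau=z$, the periods are killed by $\partial_z^2$
and $t\partial_t+\alpha$. In the other cases they are killed by
$\partial_z$ and $(t\partial_t+\alpha)(t\partial_t+\alpha-\kappa)$,
where $\kappa=0$ for $\tau=\log t$. If $D\not\subset\Delta_Y$, the
second operator can be replaced by $\partial_t$ in the first case, and
by $\partial_t^2$ in the second. Applying these operators to $u$ and
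differentiating, we get regular sections of the $T_k$ which prove J2.

The minimal discriminant is a section of $E_Y^{12}$, so
$\Delta'\cdot\gamma\le12\deg E_Y$. Let $\pi_1,\pi_2$ be a basis of the
periods. The form $\pi_1d\pi_2-\pi_2d\pi_1$ is single-valued, and
locally it is a constant multiple of $t^{-2\alpha}d\tau$. Since
$\alpha<1$, it defines a non-zero morphism
$E_Y^2\to\Omega^1_Y(2\Delta'-\Delta'')$. Contraction with $\partial_x$
or $\partial_y$ gives
$\Delta''\cdot\gamma\le2\Delta'\cdot\gamma+\eta$. Therefore
\[
N\le3\Delta'\cdot\gamma+\eta\le36\deg E_Y+\eta .
\]
This proves the bound on the slope and the assertion about $n_F$.

Finally, $T_1$ is spanned by the Wronskian
$\pi_1^3\,d(u/\pi_1)\wedge d(\pi_2/\pi_1)$, which has at most double
poles along $\Delta'$. It defines a generically surjective map
$E_Y^3(-K_Y-2\Delta')\to T_1$. Hence $\deg T_1\ge-\eta-2N$.
\end{proof}

\subsection{Descent to a curve}

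\begin{prop}\label{ell}
There is an absolute constant $C$ with the following property. Let $\A$
be an elliptic curve over $K$ with non-constant invariant and rank
$s>Cn^{2/3}$, and let $K_0$ be the algebraic closure of $\CC(J)$ in $K$.
Then $\A=\B_K$ for an elliptic curve $\B$ over $K_0$, one has
$\A(K)=\B(K_0)$, and $s\le2c+8$.
\end{prop}

\begin{proof}
Take $W=\A(K)\otimes\CC$. Since $\pi_1(\PP^2-\Delta)$ has $n$
generators, $s\le2n$. So Proposition \ref{engine} applies for large $C$,
with $\delta\lesssim n/s$. By Lemma \ref{elljet} the system survives
over every extension. For a very general $p$ we obtain an irreducible
curve $\Gamma_p$ and a subspace $W_p$ of codimension
$\lesssim n/\sqrt s$. Thus $\dim W_p\ge s/2$.

Let $\nu\in W_p$ and put $\tau=\pi_2/\pi_1$. At each point of $\Gamma_p$
near $p$, the $2$-jet of $u/\pi_1$ equals that of $a_0+a_1\tau$, where
the constants $a_0,a_1$ may depend on the point. Differentiation along
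the curve shows that the $1$-jet of $a_0'+a_1'\tau$ vanishes there. As
$d\tau\ne0$, the $a_i$ do not depend on the point. Thus some
determination of $u$ has zero $1$-jet along a branch of $\Gamma_p$. Such
a determination is unique, again because $d\tau\ne0$. So it has no
monodromy along the smooth part $\Gamma^0$ of $\Gamma_p\cap U$.
Consequently $W_p\subset W'\otimes\CC$, where
\[
W'=\ker\big(\A(K)\otimes\QQ\to H^1(\Gamma^0,\VV)\big).
\]

Let $P$ be a non-torsion section with class in $W'$. A multiple of its
restriction to $\Gamma_p$ is infinitely divisible. This restriction is
not torsion, since $p$ is very general and $\A(K)$ is countable. By the
Lang-N\'eron theorem both $\A$ and $P$ are constant along $\Gamma_p$. So
$\Gamma_p$ is a very general fiber of the pencil defined by $K_0$. Now
$\A$ is a quadratic twist of a curve over $K_0$, and the twisting double
cover splits over the general fiber. It is therefore defined over $K_0$,
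and $\A=\B_K$. A section outside $\B(K_0)$ is constant on only finitely
many fibers. Hence $P\in\B(K_0)$, and $W_1=\B(K_0)\otimes\CC$ has
dimension at least $s/2$.

Choose $\varpi$ defined over $K_0$ and a derivation $V\neq0$ vanishing
on $K_0$, with foliation $\F$. The images of the $T_k$ in
$W_1^*\otimes K$ are defined over $K_0$, so they are stable under $V$.
For any section with logarithm $u$, the rule
$f\varpi\otimes v\mapsto f\,v(u)$ defines a rational map
$E_Y\to K_\F$. This map is regular. Indeed, if $f\varpi$ generates $E_Y$
along $D$, then we can choose $u$ with $fu$ holomorphic, and
$f\,v(u)=v(fu)-fu\cdot v(f)/f$. For horizontal $D$ we can take $f=1$,
and for vertical $D$ the field $v$ is tangent to $D$. Corollary
\ref{vertical} now gives $Vu=0$. So every section is constant on the
general fiber, that is, $\A(K)=\B(K_0)$.

Finally, let $S$ be the set of places of bad reduction of $\B$ on the
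curve $B_0$ with function field $K_0$. Then
$s\le\dim H^1(B_0-S,\VV)\le2(2g(B_0)+|S|)$. By Lemma \ref{count} this is
at most $2c+8$.
\end{proof}

\section{Proof of Theorem \ref{main} and examples}\label{proofmain}

\begin{proof}[Proof of Theorem \ref{main}]
Proposition \ref{ell} settles the case of non-isotrivial elliptic
curves, so let $\A$ be isotrivial. The rank is additive over isogeny
factors, and their discriminants are contained in $\Delta$. Hence we may
assume that $\A$ is simple. In the notation of Section \ref{iso}, this
means that $A$ has no non-zero proper $G$-stable abelian subvariety.

The division algebra $\operatorname{End}_G(A)\otimes\QQ$ acts on
$H_1(A,\QQ)$, so its dimension is at most $2g$. If the space
(\ref{mwhom}) has dimension $m$ over this algebra, there is an
equivariant surjection $\Alb X\to A^m$. Choose an irreducible quotient
$L$ of $\Lie A$. The differential of this surjection gives $m$
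independent elements of $W=(H^0(X,\Omega^1)\otimes L)^G$. Thus
\[
\rk\MW(\A)\le2g\dim W .
\]
Since $|G|$ is bounded in terms of $g$, part 1 follows from Theorem
\ref{covers}.

Under the assumption of part 2, Theorem \ref{covers} provides $G_1$,
$L_1$, $G_0$ and $B$. Put $F=\CC(X)^{G_1}$ and $K_0=\CC(B)^{G_1}$. Then
$[F:K]\le\dim L\le g$. Let $A'\subset A$ be the abelian subvariety
generated by the $(h-1)A$ with $h\in G_0$, and by the differences
$P(\xi)-P(\xi')$. Here $P\in\A(K)$, and $\xi,\xi'$ lie on one component
of a general fiber of $X\dashrightarrow B$.

The subvariety $A'$ is stable under $G_1$. Its Lie algebra is killed by
the $G_1$-equivariant surjection $\Lie A\to L\to L_1$, because $G_0$
acts trivially on $L_1$ and the $L_1$-valued forms $dP$ come from $B$.
Hence $A/A'\ne0$. The group $G_1/G_0=\operatorname{Gal}(\CC(B)/K_0)$
acts on $A/A'$. Let $\B$ be the corresponding twist over $K_0$.

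For each $P\in\A(K)$ the composite $X\to A\to A/A'$ factors through
$X/G_0$, and then through $B$. So the surjection $\A_F\to\B_F$ maps
$\A(K)$ into $\B(K_0)$. The adjoint homomorphism from $\A$ to the Weil
restriction of $\B_F$ is non-zero. As $\A$ is simple, its kernel is
finite.
\end{proof}

\begin{example}\label{sym}
Let $B$ be a hyperelliptic curve of genus $m$. The composite
\[
X=B\times B\to\PP^1\times\PP^1\to\Sym^2\PP^1=\PP^2
\]
is a Galois cover whose group is dihedral of order $8$. It is branched
along a conic and $2m+2$ of its tangents. The space $H^0(X,\Omega^1)$ is
the sum of $m$ copies of the two-dimensional irreducible representation
$L$. So $\dim W=m=n/2-2$, and the term $c$ is needed in Theorem
\ref{covers} and Corollary \ref{irreg}. The two components of a non-zero
element of $W$ have a non-zero wedge product. Hence they do not come
from one pencil, and $G_1$ must be a proper subgroup.
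\end{example}

\begin{example}
Let $A_0\subset\PP^2$ be any smooth cubic, with a flex as origin. Let
$X=A\subset A_0^3$ be the surface of triples with sum zero. The quotient
of $X$ by the symmetric group $S_3$ is the dual plane, and the branch
curve is the dual sextic, which is irreducible and has nine cusps. The
identity $X\to A$ is a section of infinite order of the twist of $A$.
Thus, unlike in the cyclic case of \cite{L1}, a fiber without complex
multiplication can have positive rank even when (b) and (c) hold.
\end{example}

\section{Appendix: periods near a divisor}

For convenience we include a proof of the following standard normal
form. The notation is that of Section \ref{elliptic}.

\begin{lemma}\label{normal}
At a general point of a prime divisor $D$ there are analytic coordinates
$t,z$ with $D=\{t=0\}$, and an analytic generator $\varpi$ of $E_Y$,
with the following properties.

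1. The periods of $\varpi$ span the same complex space as $t^{-\alpha}$
and $t^{-\alpha}\tau$. Here $0\le\alpha<1$, and $\tau$ is $z$, or
$\log t$, or $t^\kappa$ with rational $\kappa>0$. If
$D\not\subset\Delta_Y$, then $\alpha=0$ and $\tau$ is $z$ or $t$.

2. Each element of $W$ has a holomorphic logarithm.
\end{lemma}

\begin{proof}
Start with a minimal Weierstrass equation. If $J$ has a pole along $D$,
then $\A$ is locally a Tate curve or its twist by $\sqrt t$. Its periods
are spanned by $t^{-\alpha}f_1$ and $t^{-\alpha}f_1\log(tf_2)$, where
$f_1,f_2$ are units and $\alpha\in\{0,\frac12\}$. We absorb the units
into $\varpi$ and $t$.

Otherwise the discriminant vanishes to order $12\alpha<12$, and after
adjoining $t^{1/12}$ the form $t^\alpha\varpi$ generates the
differentials of a smooth family. Its periods are holomorphic in
$t^{1/12}$ and $z$, and do not all vanish on $D$. Choose a basis of
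their span consisting of eigenfunctions of the monodromy. One of them is
non-zero at the general point of $D$, hence is a single-valued unit. We
absorb it into $\varpi$. The other one is then $\tau=t^\kappa f$, with
$\kappa\ge0$ and $f$ a unit. If $\tau$ is not constant on $D$, we
subtract a constant and take it for $z$. If it is constant on $D$, we
subtract this constant to get $\kappa>0$, and absorb $f$ into $t$,
rescaling $\varpi$ accordingly. For $D\not\subset\Delta_Y$ we have
$\alpha=0$, the function $\tau$ is holomorphic and $d\tau\ne0$. This
proves 1.

A multiple of any section passes through the smooth locus of the
Weierstrass model over the general point of $D$. The exponential map
from the dual of $E_Y$ to this smooth locus is surjective and locally
biholomorphic. This proves 2.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ar} D.~Arapura, \emph{Geometry of cohomology support loci for
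local systems I}, J. Algebraic Geom. 6 (1997).

\bibitem{ACL} E.~Artal Bartolo, J.~I.~Cogolludo-Agust\'in, A.~Libgober,
\emph{Albanese varieties of cyclic covers of the projective plane and
orbifold pencils}, Nagoya Math. J. 227 (2017); arXiv:1702.07328.

\bibitem{Br} M.~Brunella, \emph{Birational geometry of foliations}, IMPA
Monographs 1, Springer, 2015.

\bibitem{BM} M.~Brunella, L.~G.~Mendes, \emph{Bounding the degree of
solutions to Pfaff equations}, Publ. Mat. 44 (2000).

\bibitem{CC} F.~Catanese, C.~Ciliberto, \emph{On the irregularity of
cyclic coverings of algebraic surfaces}, in: Geometry of complex
projective varieties (Cetraro, 1990), Mediterranean Press, 1993.

\bibitem{CF} J.~I.~Cogolludo-Agust\'in, V.~Florens, \emph{Twisted
Alexander polynomials of plane algebraic curves}, J. London Math. Soc.
76 (2007); arXiv:math/0504356.

\bibitem{CL} J.~I.~Cogolludo-Agust\'in, A.~Libgober, \emph{Mordell-Weil
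groups of elliptic threefolds and the Alexander module of plane curves},
J. Reine Angew. Math. 697 (2014); arXiv:1008.2018.

\bibitem{EV} H.~Esnault, E.~Viehweg, \emph{Lectures on vanishing
theorems}, DMV Seminar 20, Birkh\"auser, 1992.

\bibitem{GMPSW} A.~Grassi, R.~Miranda, K.~Paranjape, V.~Srinivas,
T.~Weigand, \emph{Bounds on the Mordell-Weil rank of elliptic
fibrations}, arXiv:2603.24666.

\bibitem{Gr} M.~Green, \emph{Restrictions of linear series to
hyperplanes, and some results of Macaulay and Gotzmann}, in: Lecture
Notes in Math. 1389, Springer, 1989.

\bibitem{Kl} R.~Kloosterman, \emph{Cuspidal plane curves, syzygies and a
bound on the MW-rank}, J. Algebra 375 (2013); arXiv:1107.2043.

\bibitem{LN} S.~Lang, A.~N\'eron, \emph{Rational points of abelian
varieties over function fields}, Amer. J. Math. 81 (1959).

\bibitem{L1} A.~Libgober, \emph{On Mordell-Weil groups of isotrivial
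abelian varieties over function fields}, Math. Ann. 357 (2013);
arXiv:1209.4106.

\bibitem{L2} A.~Libgober, \emph{Albanese varieties of abelian covers},
J. Singul. 12 (2015), 105--123.

\bibitem{Ma} Yu.~I.~Manin, \emph{Rational points of algebraic curves
over function fields}, Izv. Akad. Nauk SSSR Ser. Mat. 27 (1963).

\bibitem{SS} M.~Sch\"utt, T.~Shioda, \emph{Elliptic surfaces}, in: Adv.
Stud. Pure Math. 60, Math. Soc. Japan, 2010.

\bibitem{Si} C.~Simpson, \emph{Iterated destabilizing modifications for
vector bundles with connection}, in: Contemp. Math. 522, Amer. Math.
Soc., 2010.

\end{thebibliography}

\end{document}
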